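# The unstable spectrum of the excited self-similar wave maps and Yang–Mills fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Corotational wave maps $\mathbb R^{1+3}\to S^3$ and equivariant Yang–Mills fields on $\mathbb R^{1+5}$ have infinitely many smooth self-similar blowup profiles $g_0,g_1,\dots$. Only $g_0$ is explicit. Numerically, $g_1$ is the critical solution at the threshold of blowup. We prove for every $n$ that the spectrum of $g_n$ in the closed right half-plane consists of the symmetry eigenvalue $1$ and exactly $n$ simple real eigenvalues larger than $2$. We deduce that $g_n$ is the only profile with $n$ zeros, and that it is nonlinearly stable with codimension exactly $n$. The proof adapts the Sturm–Liouville theory for quadratic pencils of Sukhtayev and Zumbrun and uses no computer assistance.

## 1. Introduction

### 1.1. The problem

We consider
$$u_{tt}-u_{rr}-\frac2r u_r=\frac{G(u)}{r^2}\tag{1.1}$$
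in two cases.

| | $G(u)$ | $\gamma$ | $k$ | $\ell=k-1$ | $p(u)$ |
|---|---|---|---|---|---|
| (WM) | $\sin 2u$ | $\pi/2$ | $2$ | $1$ | $2\sin^2u$ |
| (YM) | $3u(1-u^2)$ | $1$ | $3$ | $2$ | $3u^2$ |

Here $\pm\gamma$ are vacua and $G'=k(1-p)$. Case (WM) describes corotational wave maps $\mathbb R^{1+3}\to S^3$ with polar angle $\pi/2-u$. Case (YM) describes $SO(5)$-equivariant Yang–Mills fields on $\mathbb R^{1+5}$.

A *profile* is a solution $g\in C^\infty[0,1]$ of
$$g''+\frac2\rho g'+\frac{G(g)}{\rho^2(1-\rho^2)}=0,\qquad g(0)=\gamma,\quad g(1)=0 .\tag{1.2}$$
Its *index* is its number of zeros in $(0,1)$. A profile gives the blowup solution $u=g(\rho)$, where $\rho=r/(T-t)$. Bizoń [B1, B2] proved that profiles of every index $n\ge0$ exist. The only ones known explicitly are the ground states
$$g_0=\frac\pi2-2\arctan\rho\quad\text{(WM)},\qquad g_0=\frac{1-\rho^2}{1+\frac35\rho^2}\quad\text{(YM)}.\tag{1.3}$$

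Linearizing with the ansatz $u=g(\rho)+(T-t)^{-\lambda}f(\rho)$ gives
$$\mathcal T(\lambda)f:=-(1-\rho^2)f''-\frac2\rho f'+2(\lambda+1)\rho f'+\lambda(\lambda+1)f-\frac{G'(g)}{\rho^2}f=0.\tag{1.4}$$
We call $\lambda$ an *eigenvalue* if (1.4) has a nonzero solution $f\in C^\infty[0,1]$. It is *simple* if $f$ is unique up to a factor and $\mathcal T(\lambda)\tilde f=-\partial_\lambda\mathcal T(\lambda)f$ has no bounded solution $\tilde f\in C^2(0,1]$. Time translation always produces the eigenvalue $\lambda=1$, with $f=\rho g'$.

Bizoń, Chmaj and Tabor [BCT] found numerically that the wave map $g_n$ has exactly $n$ unstable modes besides this one. They conjectured that a codimension-one stable manifold of $g_1$ forms the threshold of blowup. The same picture was proposed for Yang–Mills fields in [BT, B2]. See also [BBM].

### 1.2. Previous results

**The half-plane $\operatorname{Re}\lambda>1$.** Here (1.4) is equivalent to a self-adjoint problem, and Sturm's theorem gives exactly $n$ eigenvalues [B1, B2, DA, BBM]. This is the sense in which "$n$ unstable modes" was proved in those papers. Eigenvalues in the remaining strip $0\le\operatorname{Re}\lambda\le1$ are invisible to the self-adjoint problem and need not a priori be real [B3, BBM, D3, B4].

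**The ground states.** After partial results [DSA], the strip was cleared by Costin, Donninger and Xia [CDX] for (WM), and by Costin, Donninger, Glogić and Huang [CDGH] for (YM). With [D1, D2] this gives nonlinear stability of $g_0$. The wave map result has been extended to higher dimensions [CDG], to perturbations without symmetry [WKD, DM], and to slightly deformed targets [DSW]. Codimension-one stability is known for certain explicit solutions of wave equations with power nonlinearities [GS, CGS]. All these results ultimately rest on a closed formula for a profile, a limitation stressed in [DSW].

**The excited states.** For (YM), Bizoń [B4] recently proved that the smallest eigenvalue above $1$ equals $5$ for every $n\geq1$. To our knowledge, the spectrum in the strip has not been determined for any $n\ge1$ in either model. Uniqueness and the codimension of nonlinear stability were likewise open for $n\ge1$.

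### 1.3. New results

All three theorems hold for both (WM) and (YM).

**Theorem A.** *Let $g$ be a profile of index $n\ge0$. Its eigenvalues in $\{\operatorname{Re}\lambda\ge0\}$ are $\lambda_0=1$ and exactly $n$ real numbers $2<\lambda_1<\dots<\lambda_n$. All are simple.*

Combined with [B4], this shows that the eigenvalues of the first excited Yang–Mills profile in the closed right half-plane are exactly $1$ and $5$. The case $n=0$ gives a new proof of the main theorems of [CDX, CDGH].

**Theorem B.** *For each $n\ge0$ there is exactly one profile $g_n$ of index $n$.*

For the nonlinear statement, put $u=\gamma+r^\ell v$ and $D=2\ell+3$. Then (1.1) becomes the radial wave equation
$$v_{tt}-\Delta_{\mathbb R^D}v=F(r^2,v),\tag{1.5}$$
where $F=(2rv-\sin 2rv)/r^3$ for (WM) and $F=-9v^2-3r^2v^3$ for (YM). Both are entire in $(r^2,v)$.

Write $g_n=\gamma+\rho^\ell v_n$ and $\mathbf v_n=(v_n,\ \ell v_n+\rho v_n')$. By Lemma 3.1, $v_n$ is even and analytic on $[-\rho_0,\rho_0]$ for some $\rho_0>1$. With $\mathbb B_R$ the ball of radius $R$ in $\mathbb R^D$, set
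$$\mathcal H=(H^5\times H^4)_{\rm rad}(\mathbb B_1),\qquad \mathcal Y=(H^6\times H^5)_{\rm rad}(\mathbb B_{\rho_0}),$$
$$\Lambda_R(d_0,d_1)=\big(R^\ell d_0(R\,\cdot),\,R^{\ell+1}d_1(R\,\cdot)\big)\big|_{\mathbb B_1}.$$

**Theorem C.** *For each $n$ there are constants $\varepsilon,\omega,C>0$, a neighbourhood $\mathcal U$ of $\mathbf v_n$ in $\mathcal Y$, a $C^1$ submanifold $\mathcal M\subset\mathcal U$ of codimension $n$ through $\mathbf v_n$, and a $C^1$ function $T_*:\mathcal M\to(1-\varepsilon,1+\varepsilon)$ with the following properties.*

1. *If $\mathbf d\in\mathcal M$ and $T=T_*(\mathbf d)$, then the solution of (1.5) with data $\mathbf d$ exists in the cone $\{0\le t<T,\ r\le T-t\}$, and*
$$\|\Lambda_{T-t}(v(t),v_t(t))-\mathbf v_n\|_{\mathcal H}\le C(T-t)^\omega\|\mathbf d-\mathbf v_n\|_{\mathcal Y}.\tag{1.6}$$
2. *Let $\mathbf d\in\mathcal U$ and $|T-1|<\varepsilon$. If the solution exists in this cone and the left side of (1.6) stays below $\varepsilon$, then $\mathbf d\in\mathcal M$ and $T=T_*(\mathbf d)$.*

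For $n=1$ this constructs the codimension-one stable manifold predicted in [BCT, BT]. We do not prove the further, global, conjecture that solutions on its two sides disperse and blow up respectively.

### 1.4. Method

Sukhtayev and Zumbrun [SZ], following [SYZ], study quadratic pencils $y''+Vy=\lambda f_1y+\lambda^2f_2y$ obtained by eliminating one unknown from a $2\times2$ system. Their key observation is that positivity of $f_1$ and $f_2$ can replace self-adjointness in $\operatorname{Re}\lambda\geq0$. Eigenvalues there are real and semisimple, and a monotone Maslov index counts them.

Equation (1.4) is equivalent to $\psi''=(\mu^2+V)\psi$ on a half-line, with $\mu=\lambda-1$. We write this as a system for $\psi$ and the null derivative $\chi=\psi'+\mu\psi$, and eliminate $\psi$ rather than $\chi$. Where $V<0$, setting $A=-1/V$ gives
$$(A\chi')'+(1+A'-A)\chi=\lambda\,(A'-2A)\,\chi+\lambda^2A\,\chi .\tag{1.7}$$
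If $A'>2A$, this is a pencil of Sukhtayev–Zumbrun type, and its good half-plane contains the missing strip. The passage to $\chi$ is the classical Laplace transformation of a hyperbolic equation. The gain of a strip is the red-shift effect familiar from black holes [Wa].

Our potentials change sign, so (1.7) is singular. Section 2 therefore extends the pencil's basic identity to a general weight $A$. It also computes the Maslov index over $0\le\lambda\le2$, by observing that this path is a closed loop. Section 4 constructs a suitable weight for every profile from differential inequalities.

## 2. A Sturm–Liouville theorem beyond the self-adjoint range

Let $V$ be real and analytic on $(0,\infty)$, and put $z=e^{-2x}$. Assume:

* **(V1)** $x^2V(x)$ extends analytically to $x=0$, with value $\ell(\ell+1)$, where $\ell\ge1$.
* **(V2)** For large $x$, $V=\sum_{j\ge1}V_jz^j$ is a convergent series with $V_1=-4k<0$.
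* **(V3)** There is a locally Lipschitz function $A>0$ on $(0,\infty)$ such that, with $B:=1+VA$,
$$A'\ge2A,\qquad B\ge0,\qquad B'\le-2B\qquad\text{a.e.}$$

Consider $\psi''=(\mu^2+V)\psi$, or equivalently
$$\psi'=\chi-\mu\psi,\qquad \chi'=\mu\chi+V\psi.\tag{2.1}$$
Frobenius' method gives a solution $\varphi(x,\mu)=x^{\ell+1}(1+O(x))$ that is entire and even in $\mu$. It also gives a solution which for large $x$ has the form
$$\eta(x,\mu)=e^{-\mu x}\sum_{j\ge0}c_jz^j,\qquad 4j(j+\mu)c_j=\sum_{i<j}V_{j-i}c_i .$$
We normalize by $c_0=1+\mu$ and $c_1=-k$. Then $\eta$ is nontrivial and analytic in $\operatorname{Re}\mu>-2$, and
$$\eta=e^{-\mu x}\big(1+\mu-kz+O(z^2)\big),\qquad \eta'+\mu\eta=e^{-\mu x}\big(2kz+O(z^2)\big).\tag{2.2}$$
The errors are analytic in $\mu$ and locally uniform. Solutions of $\psi''=(1+V)\psi$ that decay at infinity are proportional, so
$$\eta(\cdot,-1)=-\tfrac k2\,\eta(\cdot,1).\tag{2.3}$$
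Write $W(f_1,f_2)=f_1f_2'-f_1'f_2$, and define the Evans function $E(\mu)=W(\eta,\varphi)$.

**Theorem 2.1.** *Assume (V1)–(V3). All zeros of $E$ in $\{\operatorname{Re}\mu\ge-1\}$ are real and simple. If $E$ has a zero in $(-1,1)$, it has no other zero in $[-1,1]$.*

*Proof.* A dot denotes $\partial_\mu$. Fix $\mu$ with $\operatorname{Re}\mu\ge-1$.

**Step 1: a monotone quantity.** For $\psi=\varphi$ or $\psi=\eta$, put $\chi=\psi'+\mu\psi$ and
$$I_\psi=\frac{\operatorname{Im}(\bar\psi\chi)}{\operatorname{Im}\mu}\quad(\mu\notin\mathbb R),\qquad I_\psi=\psi\dot\chi-\chi\dot\psi=\psi^2+W(\psi,\dot\psi)\quad(\mu\in\mathbb R).$$
Let $Q=\operatorname{Re}(\bar\psi\chi)$. In both cases (2.1) gives
$$I_\psi'=2Q,\qquad (|\psi|^2)'=2Q-2\operatorname{Re}\mu\,|\psi|^2,\qquad(|\chi|^2)'=2VQ+2\operatorname{Re}\mu\,|\chi|^2 .$$
Define
$$K_\psi=A|\chi|^2-B|\psi|^2+I_\psi .$$
The coefficient of $Q$ in $K_\psi'$ is $2(AV-B+1)=0$. Hence, by (V3),
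$$K_\psi'=(A'+2A\operatorname{Re}\mu)\,|\chi|^2+(-B'+2B\operatorname{Re}\mu)\,|\psi|^2\ \ge0 .\tag{2.4}$$

As $x\to0$, $A$ is bounded because it is positive and increasing, and so $B=O(x^{-2})$. Thus $K_\varphi(0+)=0$, and (2.4) gives
$$K_\varphi\ge0\quad\text{on }(0,\infty).\tag{2.5}$$

As $x\to\infty$, (V3) gives $B\to0$, so $Az\to1/(4k)$. Put $\zeta=z\,e^{-2x\operatorname{Re}\mu}$. For $\psi=\eta$, (2.2) gives $A|\chi|^2=(k+o(1))\zeta$ and $I_\eta=(-2k+o(1))\zeta$, for real and nonreal $\mu$ alike. Since $B\ge0$,
$$K_\eta<0\quad\text{for large }x.\tag{2.6}$$

**Step 2: reality and simplicity.** Suppose $E(\mu)=0$, so that $\eta=c\varphi$ with $c\ne0$. If $\mu\notin\mathbb R$, then $K_\eta=|c|^2K_\varphi$, which contradicts (2.5) and (2.6). So $\mu$ and $c$ are real. Evaluating at large $x$,
$$c\dot E(\mu)=c^2W(\varphi,\dot\varphi)-W(\eta,\dot\eta)=c^2K_\varphi-K_\eta>0 .\tag{2.7}$$

**Step 3: the index of the loop.** By (2.2) we can fix $x$ so large that $\eta'+\mu\eta>0$ for all $\mu\in[-1,1]$. At this $x$, write $(\psi,\psi')=R_\psi(\sin\theta_\psi,\cos\theta_\psi)$, with $R_\psi>0$ and $\theta_\psi$ continuous in $\mu\in[-1,1]$. Let $\Theta=\theta_\eta-\theta_\varphi$. Then
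$$E=R_\eta R_\varphi\sin\Theta,\qquad \dot\theta_\psi=-W(\psi,\dot\psi)/R_\psi^2 .$$
At a zero of $E$, (2.7) gives $\dot\Theta=c\dot E/R_\eta^2>0$. So $\Theta$ meets each level in $\pi\mathbb Z$ at most once, and does so going upwards.

Since $\varphi$ is even in $\mu$, we have $\theta_\varphi(1)=\theta_\varphi(-1)$. Since $\cos\theta_\eta+\mu\sin\theta_\eta>0$, we may choose the branch with $|\theta_\eta-\arctan\mu|<\pi/2$. Then $\theta_\eta(1)-\theta_\eta(-1)$ lies in $(-\pi/2,3\pi/2)$. By (2.3) it is an odd multiple of $\pi$. Therefore
$$\Theta(1)-\Theta(-1)=\pi .$$

If $\mu_1<\mu_2$ are zeros in $[-1,1]$, then
$$\Theta(-1)\le\Theta(\mu_1),\qquad\Theta(\mu_1)+\pi\le\Theta(\mu_2),\qquad\Theta(\mu_2)\le\Theta(1).$$
All three must be equalities, which forces $\mu_1=-1$ and $\mu_2=1$. ∎

## 3. Profiles and modes

We use the variables
$$\rho=\tanh x=\frac1y=\frac1{\cosh s},\qquad z=e^{-2x}=\frac{y-1}{y+1},\qquad \partial_x=-(y^2-1)\partial_y .$$
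The light cone is $y=1$ and the centre is $y=\infty$. The equation in (1.2) takes the equivalent forms
$$(y^2-1)g_{yy}+G(g)=0,\qquad g_{ss}-\coth s\;g_s+G(g)=0.\tag{3.1}$$
With $\Pi(u)=\int_0^uG$, the energy $\mathcal E=\frac12g_s^2+\Pi(g)$ satisfies
$$\mathcal E_s=\coth s\;g_s^2\ge g_s^2 .\tag{3.2}$$

In both models $G$ is odd and $p$ is even. On $(0,\gamma)$, $G(u)/u$ decreases strictly from $k$ to $0$, and $p$ increases strictly from $0$ to $k$. Moreover
$$p(u)\le ku^2,\qquad|p'(u)|\le2k|u|,\qquad p'G=2p(k-p).\tag{3.3}$$

For $a\in\mathbb R$, let $g^a$ be the solution of (3.1) with $g=0$ and $g_y=a$ at $y=1$. Picard iteration in a complex disc for
$$g(y)=a(y-1)-\int_1^y(y-\xi)\frac{G(g(\xi))}{\xi^2-1}\,d\xi$$
shows that $g^a$ exists, is unique, and is analytic in $(y,a)$, including at $y=1$. The next lemma is essentially contained in [B1, B2].

**Lemma 3.1.**

1. *Every profile equals some $g^a$ with $a\neq0$ and $|g^a|<\gamma$ on $[1,\infty)$. Conversely, for any such $g^a$, one of $\pm g^a$ is a profile.*
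2. *A profile has the form $\gamma+\rho^\ell v(\rho)$, with $v$ even and analytic near $[-1,1]$.*
3. *For a profile of index $n$, $g_y$ has exactly $n$ zeros in $(1,\infty)$. If $y_*\ge1$ is the largest zero of $g$, then $g>0$ and $g_y>0$ on $(y_*,\infty)$.*

*Proof.* For a profile, $\mathcal E$ increases strictly to $\Pi(\gamma)$. Hence $g$ never equals $\pm\gamma$ at finite $y$, and $|g|<\gamma$.

Conversely, let $g=g^a$ with $a\ne0$ and $|g|<\gamma$. Then $\mathcal E\le\Pi(\gamma)$, since otherwise $|g_s|$ would eventually be bounded below. By (3.2), $g_s\in L^2$. As $g_{ss}$ is bounded for $s\geq 1$, we get $g_s\to0$. So $\Pi(g)$ has a positive limit, and $g$ tends to a nonzero root of $G$, say $\gamma$.

The function $q=\gamma-g$ tends to zero and solves
$$q_{ss}-\coth s\,q_s=(\ell(\ell+1)+O(q))\,q.$$
The limiting exponents are $-\ell$ and $\ell+1$. So $q$ decays exponentially, the coefficients converge exponentially, and therefore $q=O(e^{-\ell s})$. Thus $v=(g-\gamma)/\rho^\ell$ is a bounded solution of
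$$(\rho^{2\ell+2}v')'=\rho^{2\ell+2}\,\frac{\ell(\ell+1)v-F(\rho^2,v)}{1-\rho^2}.$$
Boundedness forces $\rho^{2\ell+2}v'\to0$ as $\rho\to0$. Integrating twice gives a Volterra equation, whose unique solution is even and analytic by Picard iteration. This proves 1 and 2.

As a function of $y$, $g$ is strictly concave where positive and strictly convex where negative. So it has exactly one critical point between consecutive zeros, counting $y=1$, and none after the last zero. This proves 3. ∎

Fix a profile and write $p=p(g)$. The standard substitution
$$\mu=\lambda-1,\qquad\psi=\tanh x\,(\cosh x)^{-\mu}f\tag{3.4}$$
turns (1.4) into $\psi''=(\mu^2+V)\psi$, with
$$V=-\frac{G'(g)}{\sinh^2x}=k(p-1)(y^2-1).\tag{3.5}$$
By Lemma 3.1, (V1) and (V2) hold with the values of $\ell$ and $k$ in the table.

Let $f^L(\cdot,\lambda)$ and $f^R(\cdot,\lambda)$ correspond to $\varphi$ and $\eta$ under (3.4). Then $\rho^{-\ell}f^L$ is even and analytic at $\rho=0$. The function $f^R=\rho^{-1}(\frac{1+z}2)^\mu\sum c_jz^j$ is analytic at $\rho=1$.

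**Lemma 3.2.** *Let $\operatorname{Re}\lambda\ge0$. Every solution of (1.4) that is bounded near $\rho=0$ is a multiple of $f^L$. Every solution that is $C^2$ up to $\rho=1$ is a multiple of $f^R$. Hence $\lambda$ is an eigenvalue if and only if $E(\lambda-1)=0$. It is simple if this zero is simple.*

*Proof.* The first claim holds because the exponents at $\rho=0$ are $\ell$ and $-\ell-1$.

A solution that is $C^2$ up to $\rho=1$ satisfies the nontrivial linear relation
$$2\lambda f'(1)+(\lambda^2+\lambda-k)f(1)=0.$$
So its Wronskian with $f^R$ vanishes at $\rho=1$. By Abel's formula this Wronskian is a constant times $\rho^{-2}(1-\rho^2)^{-\lambda}$. Since $\operatorname{Re}\lambda\ge0$, the constant is zero.

Finally, let $f=f^R=cf^L$, and suppose $\tilde f$ is as in the definition of simplicity. Then $\tilde f-\partial_\lambda f^R$ and $\tilde f-c\,\partial_\lambda f^L$ solve (1.4), and by the first two claims both are multiples of $f$. Hence
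$$\partial_\lambda W(f^R,f^L)=W(\partial_\lambda f^R-c\,\partial_\lambda f^L,f^L)=0 .$$
As $W(f^R,f^L)$ is $E(\lambda-1)$ times a nonvanishing factor, the zero of $E$ is multiple. ∎

## 4. Construction of the weight

Throughout this section $g$ is a profile of index $n$, regarded as a function of $y$. Its largest zero is $y_*$, and $s_*$ is the corresponding value of $s$. If $n=0$, then $y_*=1$. We prove one differential inequality for $p$ on each side of $y_*$.

### 4.1. The oscillatory region

Here $n\ge1$. Let $m=\max_{[1,y_*]}|g|$. By (3.2), this maximum is attained at the last critical point $y_m$. On $[y_m,y_*]$, $g$ increases from $-m$ to $0$.

**Lemma 4.1.** *We have $m^2<3/16$ for (WM) and $m^2<1/10$ for (YM). In both cases*
$$\tfrac95\,k^{3/2}m^2<1.\tag{4.1}$$

*Proof.* We first bound $g_s(s_*)$ using a barrier $h$ on $[0,\gamma]$. For (WM), write $S=\sin u$ and take $h=\frac15(4+S)\cos u$. Then
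$$1-h'=\tfrac15(4+4S+2S^2),\qquad h(1-h')-G=\tfrac2{25}(1-S)^2(8+S)\cos u .$$
For (YM), take $h=\frac17(1-u)(5+9u)$. Then
$$1-h'=\tfrac17(3+18u),\qquad h(1-h')-G=\tfrac{15}{49}(1-u)^3 .$$
All four expressions are nonnegative. For $s\ge s_*$ we have $g_s>0$, so $Z=g_s-h(g)$ satisfies
$$Z_s\ge(1-h')g_s-G\ge(1-h')Z .$$
Since $Z\to0$ as $s\to\infty$, it cannot be positive anywhere on $[s_*,\infty)$. Therefore
$$g_s(s_*)^2\le h(0)^2=\tfrac{16}{25}\quad\text{(WM)},\qquad g_s(s_*)^2\le h(0)^2=\tfrac{25}{49}\quad\text{(YM)}.\tag{4.2}$$

Now let $(m_0^2,\kappa)=(\frac3{16},\frac74)$ for (WM) and $(m_0^2,\kappa)=(\frac1{10},\frac{27}{10})$ for (YM). Then $G(u)\ge\kappa u$ on $[0,m_0]$. For (WM) this follows from $\sin2u\ge2u-\frac43u^3$.

Suppose $m\ge m_0$. On the part of $[y_m,y_*]$ where $g\ge-m_0$, monotonicity of $\mathcal E$ gives
$$g_s^2\ge2(\Pi(m_0)-\Pi(g))\ge\kappa(m_0^2-g^2).$$
Integrating (3.2) from $y_m$ to $y_*$, we obtain
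$$g_s(s_*)^2\ge2\Pi(m_0)+2\int_{-m_0}^0\sqrt{\kappa(m_0^2-u^2)}\,du\ge m_0^2\Big(\kappa+\frac\pi2\sqrt\kappa\Big).$$
The right side exceeds $0.71$ for (WM) and $0.52$ for (YM). Both contradict (4.2), since $16/25=0.64$ and $25/49<0.511$.

Finally, the square of $\frac95k^{3/2}m_0^2$ is $729/800$ for (WM) and $2187/2500$ for (YM). This gives (4.1). ∎

**Lemma 4.2.** *We have $y_*\ge4$, and $|g|\sqrt{\dfrac{y+1}{y-1}}\le\dfrac95m$ on $(1,y_*]$.*

*Proof.* Let $w=(y-1)(4-y)/(y+1)$. On $(1,4)$,
$$w_{yy}+\frac{kw}{y^2-1}=\frac{k(y+1)(4-y)-20}{(y+1)^3}<0,$$
because $k(y+1)(4-y)\le75/4$. Before the first zero of $g$ in $(1,\infty)$, we also have $|g|_{yy}+k|g|/(y^2-1)\ge0$. So the quantity $|g|_yw-|g|w_y$, which vanishes at $y=1$, increases as long as $y<4$ and $g\neq0$. Thus $|g|/w$ increases there. It follows that $g$ has no zero in $(1,4)$.

For $2\le y\le y_*$, the stated bound holds because $\sqrt3<9/5$. For $1<y\le2$, we have $|g|\le m\,w/w(2)=\frac32mw$. Using $\frac{y-1}{y+1}\le\frac{2y-1}9$ and then the AM–GM inequality,
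$$g^2\,\frac{y+1}{y-1}\le\frac{m^2}4(4-y)^2(2y-1)\le\frac{m^2}4\Big(\frac73\Big)^3<\frac{81}{25}m^2 .\qquad∎$$

**Lemma 4.3.** *On $(1,y_*]$ we have $p<1$ and*
$$(y+1)\,p_y\le2(1-p).\tag{4.3}$$

*Proof.* By (3.3) and (4.1), $p\le km^2<1$. On $[y_m,y_*]$ we have $p_y\le0$, so (4.3) holds there.

For $y\le y_m$, put $\nu=\sqrt{m^2-g^2}\in[0,m]$. By (3.2),
$$(y^2-1)g_y^2\le2(\Pi(m)-\Pi(g))\le k\nu^2.$$
With (3.3) and Lemma 4.2 this gives
$$\tfrac12(y+1)p_y+p\le k\big[(y+1)|g||g_y|+g^2\big]\le k\big[\tfrac95\sqrt k\,m\nu+m^2-\nu^2\big].$$
Since $\frac95\sqrt k>2$, the right side increases in $\nu\in[0,m]$. It is therefore at most $\frac95k^{3/2}m^2<1$. ∎

### 4.2. The monotone region

**Lemma 4.4.** *For every $n\ge0$ and $y>y_*$,*
$$\tfrac12(y^2-1)\,p_y+(y-1)(p-1)_+\ge p.\tag{4.4}$$

*Proof.* Let $Z=yg_y-G(g)/k$. For $y>y_*$, (3.1) gives
$$yZ_y=pZ+G(g)\Big(\frac pk-\frac{y^2}{y^2-1}\Big)\le pZ .$$
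Since $Z\to0$ as $y\to\infty$, it cannot be negative anywhere on $(y_*,\infty)$. By (3.3), it follows that $yp_y\ge2p(1-p/k)$. So the left side of (4.4) is at least
$$(y-1)\big[p(1-p/k)+(p-1)_+\big].$$
The bracket is at least $p/2$. For $0\le p\le1$ this follows from $k\ge2$. For $1\le p\le k$ the bracket is concave in $p$, and the inequality holds at both endpoints. This proves (4.4) when $y\ge3$. By Lemma 4.2, that covers all $n\geq1$.

It remains to treat $n=0$ and $1<y\le3$. We first check that (1.3) is the only profile of index $0$. Suppose $g$ and $\tilde g$ are two, with $g_y(1)>\tilde g_y(1)>0$. As long as $g>\tilde g$,
$$(g_y\tilde g-g\tilde g_y)_y=\frac{g\tilde g}{y^2-1}\Big(\frac{G(\tilde g)}{\tilde g}-\frac{G(g)}g\Big)>0 .$$
So $g/\tilde g$ starts above $1$ and increases for all $y$. This contradicts $g/\tilde g\to1$.

From (1.3), the quotient $(y^2-1)p_y/(2p)$ equals $4y/(y^2+1)$ for (WM) and $16y/(5y^2+3)$ for (YM). Both are at least $1$ on $[1,3]$. ∎

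### 4.3. The weight

**Proposition 4.5.** *For every profile, the potential (3.5) satisfies (V3).*

*Proof.* Let $y_1>y_*$ be the unique point at which $p=1$. Define
$$A=\frac{b}{k(y^2-1)},\qquad b=\begin{cases}1/(1-p),&1<y\le y_*,\\ 1,&y_*\le y\le y_1,\\ (y+1)^2/(y_1+1)^2,&y\ge y_1.\end{cases}$$
The function $b$ is positive, continuous and piecewise smooth, and $B=1+b(p-1)$.

Since $e^{-2x}A=b/(k(y+1)^2)$, the condition $A'\ge2A$ says that $b/(y+1)^2$ is nonincreasing in $y$. On the first interval this is (4.3). On the other two it is obvious.

The remaining conditions read $B\ge0$ and $(y^2-1)B_y\ge2B$. On the first interval $B=0$. On the second, $B=p$ and (4.4) applies. On the third, $b\ge1$ and $p\ge1$, so $0<B\le bp$, and (4.4) gives
$$(y^2-1)B_y=b\big[(y^2-1)p_y+2(y-1)(p-1)\big]\ge2bp\ge2B.\qquad∎$$

## 5. Proof of Theorem A

By Proposition 4.5, Theorem 2.1 applies. Together with Lemma 3.2, it shows that all eigenvalues with $\operatorname{Re}\lambda\ge0$ are real and simple. The symmetry mode $f=\rho g'$ gives $E(0)=0$. Hence $\lambda=1$ is the only eigenvalue in $[0,2]$.

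The eigenvalues $\lambda>1$ are counted as in [B1, B2]. The operator $H=-\partial_x^2+V$ on $L^2(0,\infty)$ is limit point at both ends, is bounded below, and has essential spectrum $[0,\infty)$. For $\mu>0$, $E(\mu)=0$ holds exactly when $-\mu^2$ is an eigenvalue of $H$. We use the oscillation theorem [We, Ch. 14], [GST]:

> **(O)** Let $\epsilon\le0$, and let $\psi\not\equiv0$ be a real solution of $-\psi''+V\psi=\epsilon\psi$ that is square integrable near at least one endpoint. Then the number of zeros of $\psi$ in $(0,\infty)$ equals the number of eigenvalues of $H$ strictly below $\epsilon$.

Under (3.4), the symmetry mode becomes $\psi=-g_y$, a solution with $\epsilon=0$ that is square integrable near $x=0$. It has $n$ zeros by Lemma 3.1. So there are exactly $n$ eigenvalues $\lambda>1$, and by the first paragraph they all exceed $2$. ∎

In particular, all $n$ negative eigenvalues of $H$ lie strictly below $-1$.

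## 6. Proof of Theorem B

Existence is proved in [B1, B2]. For $a>0$, let $N(a)$ be the number of zeros of $g^a$ in $y>1$ before $|g^a|$ first reaches $\gamma$. If it never does, we count all zeros and call $a$ *connecting*. By Lemma 3.1, $N(a)$ is finite, and the profiles of index $n$ are exactly the functions $(-1)^ng^a$ with $a$ connecting and $N(a)=n$.

If $a_*$ is not connecting, then the zeros of $g^{a_*}$ and its first crossing of $\pm\gamma$ are transversal. So $N$ is constant near $a_*$.

Let $a_*$ be connecting, with $N(a_*)=n$, and put $\sigma=(-1)^n$. We claim that for $a$ near $a_*$,
$$N(a)=n\quad\text{if }a>a_*,\qquad N(a)\ge n+1\quad\text{if }a<a_*.\tag{6.1}$$

The function $\xi=\partial_ag^a|_{a=a_*}$ solves (1.4) with $\lambda=0$. It is analytic at $y=1$, where $\xi=0$ and $\xi_y=1$. By Lemma 3.2 and (2.3), $\xi\sinh x$ is a multiple of $\eta(\cdot,1)$. Applying (O) with $\epsilon=-1$ shows that $\xi$ has exactly $n$ zeros in $y>1$. So $\sigma\xi>0$ for large $y$.

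Since $0$ is not an eigenvalue, $\xi$ is unbounded as $y\to\infty$. Let $u_1\in(0,\gamma)$ satisfy $p(u_1)=1$. We can then fix $Y$ beyond the last zero of $g^{a_*}$ such that
$$\sigma g^{a_*}(Y)>u_1,\qquad\sigma\xi(Y)>0,\qquad\sigma\xi_y(Y)>0 .$$

For $a\ne a_*$ near $a_*$, the solution $g^a$ has exactly $n$ zeros on $(1,Y]$, satisfies $|g^a|<\gamma$ there, and has $\sigma g^a(Y)>u_1$. The difference $\delta=\sigma(g^a-g^{a_*})$ and its derivative both have the sign of $a-a_*$ at $Y$.

Since $G'<0$ on $(u_1,\gamma)$, we have $\delta_{yy}/\delta>0$ for $y\geq Y$ as long as $\sigma g^a\in(u_1,\gamma)$. So $|\delta|$ grows at least linearly, and $\sigma g^a$ must leave this interval. If $a>a_*$, it leaves through $\gamma$, and $N(a)=n$. If $a<a_*$, it leaves through $u_1$ with nonpositive slope, and strict concavity forces another zero. This proves (6.1).

Thus every $a_*>0$ has a neighbourhood in which $N\ge N(a_*)$ on the left and $N\le N(a_*)$ on the right. A function on an interval with this property is nonincreasing. If $a_1<a_2$ are both connecting, then (6.1) gives $N(a_1)\ge N(a_2)+1$. So each index occurs at most once. ∎

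## 7. Proof of Theorem C

Given Theorem A, we follow the semigroup approach of [D1, GS]. Put
$$\tau=\log\frac T{T-t},\qquad\Psi(\tau)=\Lambda_{T-t}(v(t),v_t(t))-\mathbf v_n .$$
Equation (1.5) in the cone becomes
$$\partial_\tau\Psi=(L_0+L_1)\Psi+\mathbf N(\Psi),\qquad\Psi(0)=\mathbf U(\mathbf d,T):=\Lambda_T\mathbf d-\mathbf v_n,\tag{7.1}$$
where
$$L_0\Psi=\big(\Psi_2-(\rho\partial_\rho+\ell)\Psi_1,\ \ \Delta\Psi_1-(\rho\partial_\rho+\ell+1)\Psi_2\big),\qquad L_1\Psi=\big(0,\ \partial_vF(\rho^2,v_n)\Psi_1\big),$$
and $\mathbf N$ is the Taylor remainder of $F$. By a solution in the cone we mean a continuous $\mathcal H$-valued solution of (7.1) in Duhamel form.

Since $D\le7$, $H^5(\mathbb B_1)$ is an algebra. So $\mathbf N$ is smooth on $\mathcal H$, with $\mathbf N(0)=0$ and $\mathbf N'(0)=0$. The operator $L_1$ is compact by Rellich's theorem.

**The free flow.** Extend data in $\mathcal H$ boundedly to $\mathbb R^D$, solve the free wave equation up to time $1-e^{-\tau}$, and apply $\Lambda_{e^{-\tau}}$. By finite speed of propagation and scaling, this defines a $C_0$-semigroup $S_0$ on $\mathcal H$. Its generator acts as $L_0$, and its domain contains all radial pairs that are smooth on $\overline{\mathbb B}_1$.

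For $0\le t\le1$, the free wave is bounded in $H^5\times H^4(\mathbb R^D)\subset L^\infty\times L^\infty$. After rescaling, the $L^2(\mathbb B_1)$ norms are $O(e^{-\ell\tau})$, and the top-order seminorms are $O(e^{-(\ell+5-D/2)\tau})$. Hence $\|S_0(\tau)\|\le Ce^{-\ell\tau}$.

**The linearized flow.** Let $S$ be the semigroup generated by $L=L_0+L_1$. A compact perturbation does not change the essential growth bound, which is therefore at most $-\ell$. Consequently, the spectrum of $L$ in $\{\operatorname{Re}\lambda\ge-\frac12\}$ consists of finitely many eigenvalues of finite algebraic multiplicity, and $S$ decays exponentially on the complementary spectral subspace [EN, §IV.2 and §V.3].

Suppose $L\Psi=\lambda\Psi$ with $\Psi\ne0$ and $\operatorname{Re}\lambda\ge0$. Then $\Psi_2=(\lambda+\ell+\rho\partial_\rho)\Psi_1$, and $f=\rho^\ell\Psi_1$ solves (1.4). By Sobolev embedding for radial functions, $f$ is bounded and lies in $C^2(0,1]$. So $\lambda$ is an eigenvalue of (1.4), by Lemma 3.2. Conversely, each eigenfunction of (1.4) gives a smooth eigenvector of $L$.

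In the same way, a Jordan chain of $L$ would give a bounded $\tilde f\in C^2(0,1]$ with $\mathcal T(\lambda)\tilde f=-\partial_\lambda\mathcal T(\lambda)f$. Theorem A excludes this.

So the spectral projection $P$ for $\{\operatorname{Re}\lambda\ge0\}$ has rank $n+1$. Its range is spanned by real eigenvectors $\mathbf e_0,\dots,\mathbf e_n$ for $\lambda_0,\dots,\lambda_n$. For some $\omega>0$ and all $\tau\geq0$,
$$\|S(\tau)(1-P)\|\le Ce^{-2\omega\tau},\qquad\|S(-\tau)P\|\le Ce^{-\tau}.$$

**The stable manifold.** For small $\mathbf q\in\ker P$, consider the Lyapunov–Perron equation
$$\Psi(\tau)=S(\tau)\mathbf q+\int_0^\tau S(\tau-\tau')(1-P)\mathbf N(\Psi(\tau'))\,d\tau'-\int_\tau^\infty S(\tau-\tau')P\,\mathbf N(\Psi(\tau'))\,d\tau'.\tag{7.2}$$
Its bounded solutions are exactly the bounded solutions of the evolution equation in (7.1) with $(1-P)\Psi(0)=\mathbf q$.

Apply the implicit function theorem to (7.2), both in the norm $\sup_\tau\|\Psi\|$ and in the norm $\sup_\tau e^{\omega\tau}\|\Psi\|$. It gives a unique small bounded solution, which is $C^1$ in $\mathbf q$ and satisfies
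$$\|\Psi(\tau)\|\le Ce^{-\omega\tau}\|\mathbf q\|.$$
The map $\Phi(\mathbf q)=P\Psi(0)$ is $C^1$, with $\Phi(0)=0$ and $\Phi'(0)=0$. Thus the solution of (7.1) is global and stays small precisely when
$$\Gamma(\mathbf d,T):=P\,\mathbf U(\mathbf d,T)-\Phi\big((1-P)\mathbf U(\mathbf d,T)\big)=0 .$$

**The blowup time.** Since $\mathcal Y$ has one more derivative than $\mathcal H$, the maps $\mathbf U$ and $\Gamma$ are $C^1$ near $(\mathbf v_n,1)$. At that point $\partial_T\mathbf U$ is the symmetry eigenvector, with first component $\rho^{1-\ell}g_n'$. We take it as $\mathbf e_0$, so that $\partial_T\Gamma=\mathbf e_0$. Also $\partial_{\mathbf d}\Gamma=P\Lambda_1$ maps onto $\operatorname{ran}P$, because $\Lambda_1\mathcal Y$ is dense in $\mathcal H$ and $P$ has finite rank.

Write $\Gamma=\sum_{j=0}^n\Gamma_j\mathbf e_j$. The equation $\Gamma_0=0$ has a unique local $C^1$ solution $T=T_*(\mathbf d)$. The map
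$$\mathbf d\mapsto(\Gamma_1,\dots,\Gamma_n)(\mathbf d,T_*(\mathbf d))\in\mathbb R^n$$
is a submersion at $\mathbf v_n$. Its zero set $\mathcal M$ is therefore locally a $C^1$ manifold of codimension $n$.

Statement 1 follows from $\|\mathbf U(\mathbf d,T_*(\mathbf d))\|_{\mathcal H}\le C\|\mathbf d-\mathbf v_n\|_{\mathcal Y}$. Statement 2 follows from uniqueness for (7.2) and for $T_*$, on choosing first $\varepsilon$ and then $\mathcal U$ small. ∎
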